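\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setup}[theorem]{}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ddb}{i\partial\bar\partial}

\begin{document}

\title[Torsion points and bases of general type]
{Torsion points of abelian varieties and bases of general type}
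\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a geometrically simple abelian variety of maximal variation over the
function field of a projective manifold $V$ of any positive dimension.
We show that $V$ is of general type, and hyperbolic modulo a proper closed subset,
once $A$ has a rational torsion point or cyclic subgroup whose order is large
in terms of $\dim A$ alone. We also show that the Bombieri--Lang conjecture implies
the uniform boundedness of $\ell$-primary torsion for abelian varieties of given
dimension over number fields of given degree.
\end{abstract}

\subjclass[2020]{14K10, 11G10, 14G05, 32Q45}
\keywords{abelian variety, torsion point, general type, theta function}

\maketitle

\section{Introduction}

Varieties are complex unless another ground field is named.
The principal results are Theorems \ref{ThA}--\ref{ThC}.
Background on abelian varieties and on hyperbolicity can be found in \cite{BL} and \cite{Ko}.

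Let $A$ be an abelian variety over $K=\C(V)$. Its {\it variation} $\Var(A)$ is the dimension
of the image of $V$ in moduli. It is independent of the polarization, is invariant under isogeny,
and does not increase on passing to a quotient. We say that $A$ is {\it isotrivial} if $\Var(A)=0$,
and has {\it maximal variation} if $\Var(A)=\dim V$.
We call $V$ {\it pseudo-hyperbolic} if it is Kobayashi hyperbolic modulo a proper
Zariski-closed subset; this subset then contains all entire curves.

\begin{theorem}\label{ThA}
For every $g\ge1$ there is a positive integer $n_0=n_0(g)$ with the following property.
Let $V$ be a projective manifold of dimension $d\ge1$, $A$ an abelian variety of dimension $g$
over $K=\C(V)$, and $P\in A(K)$ a point such that:
\begin{itemize}
\item[(1)] $P$ has finite order; and
\item[(2)] every abelian $K$-subvariety of $A$ containing $n_0P$ has maximal variation.
\end{itemize}
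Then $V$ is of general type and pseudo-hyperbolic.
\end{theorem}

Condition (2) holds when $A$ is simple of maximal variation and $P$ has order $>n_0$.
Maximal variation of $A$ alone is not enough (Example \ref{ex}).
Nothing is assumed about the degree of a polarization or about semistability.

For a {\it full} level structure in place of one point, hyperbolicity was proved by Nadel \cite{Na}
(see also \cite{HT}). Statements on general type are due to Abramovich and V\'arilly-Alvarado \cite{AV}
and, uniformly in $V$, to Brunebarbe \cite{Br}. These proofs use that the level cover is highly
ramified along the whole boundary, which is false for a single torsion point.
Bakker and Tsimerman \cite{BT} treated a single point in the presence of real multiplication.
When $V$ is a curve, Looper and Yap \cite{LY} recently proved the geometric torsion conjecture;
see also Gao and Gu \cite{GG}. To our knowledge, the case of a single point over a base of
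higher dimension has remained open in general.

Without condition (2), we have the following alternative.

\begin{theorem}\label{ThB}
Let $V$ be a projective manifold, $A$ an abelian variety of dimension $g$ over $K=\C(V)$,
and $P\in A(K)$ a torsion point. Then at least one of the following holds:
\begin{itemize}
\item[(1)] $n_0(g)P$ lies in an isotrivial abelian $K$-subvariety of $A$;
\item[(2)] there is a dominant rational map from $V$ to a pseudo-hyperbolic projective manifold
of general type and of positive dimension.
\end{itemize}
\end{theorem}

The {\it Bombieri--Lang conjecture over $\Q$} asserts that $W(\Q)$ is not Zariski dense,
for every geometrically integral smooth projective $\Q$-variety $W$ of general type with $\dim W>0$.

\begin{theorem}\label{ThC}
Assume the Bombieri--Lang conjecture over $\Q$. Let $g,\delta\ge1$ and let $\ell$ be a prime.
Then there is a constant $C(g,\delta,\ell)$ such that
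$$\# A(k)[\ell^\infty]\le C(g,\delta,\ell)$$
for every number field $k$ of degree $\le\delta$ and every abelian variety $A$ of dimension $g$ over $k$.
\end{theorem}

Such bounds are known unconditionally for elliptic curves (Manin \cite{Ma}, Merel \cite{Me}) and for
one-parameter families (Cadoret and Tamagawa \cite{CT}; see also \cite{JSX}).
Under the Bombieri--Lang conjecture, Cadoret \cite{Ca} treated abelian surfaces with real
multiplication, and \cite{AV} excludes full level $\ell^r$ structures for large $r$.

The next two corollaries follow from Theorem \ref{ThA} and are unconditional.

\begin{corollary}\label{CorA}
Let $M$ be the coarse moduli space of $g$-dimensional abelian varieties with a polarization of a
given degree and a point of order $n>\max\{n_0(g),4^g\}$, and $\overline M$ a projective
compactification. Let $x\in M$ correspond to a simple abelian variety.
Then every positive-dimensional subvariety of $\overline M$ through $x$ is of general type,
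and no entire curve in $\overline M$ passes through $x$.
\end{corollary}

\begin{corollary}\label{CorB}
Let $V$ be a projective manifold of positive dimension, and $A$ a geometrically simple abelian variety
of dimension $g$ and maximal variation over $K=\C(V)$. Suppose that $A(\overline K)$ has a
Galois-stable finite cyclic subgroup whose order is large enough in terms of $g$.
Then $V$ is of general type and pseudo-hyperbolic.
\end{corollary}

\begin{setup}
{\bf Ingredients of the proofs.}
We evaluate a basis of theta functions of high level at multiples of $P$ and take the determinant.
Together with a cusp form, it gives a function which vanishes to high order, compared with its weight,
wherever the local monodromy is non-trivial, whether finite or infinite (Claim \ref{key}).
The principle that torsion points must not cluster at bad places goes back to Hindry and
Silverman \cite{HS}; for determinants of sections as a measure of clustering, and for the case of
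curves, see Looper \cite{Lo} and \cite{LY}. Multiplying the Siegel metric by the norm of a
modular form is Nadel's device \cite{Na}. We also use Boucksom's bigness criterion \cite{Bo},
Zarhin's trick \cite{Za}, and the stabilizer argument familiar from zero estimates \cite{Ph}.
\end{setup}

Our proof of Theorem \ref{ThC} treats one prime at a time, and does not answer the following.

\begin{question}
Does the Bombieri--Lang conjecture imply that $A(k)[\ell]=0$ for all primes $\ell$ which are large in
terms of $\dim A$ and $[k:\Q]$?
\end{question}

\begin{remark}
Applied over $\PP^1$ to a Weil restriction, Theorem \ref{ThB} bounds the torsion of an abelian variety
without isotrivial part over a curve, in terms of $g$ and the gonality. This consequence is due to
\cite{LY}, whose results we do not use.
\end{remark}

\begin{example}\label{ex}
Let $n\ge5$, let $(E_1,P_1)$ be the universal elliptic curve with a point of order $n$ over the
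function field of $X_1(n)$, and let $E_2$ be a non-isotrivial elliptic curve over $\C(\PP^1)$.
Over $V=X_1(n)\times\PP^1$, the product $E_1\times E_2$ has maximal variation, no isotrivial
factor, and the point $(P_1,0)$ of order $n$. Yet $V$ is ruled.
\end{example}

\section{Proofs of Theorems \ref{ThA}--\ref{ThC}}

All fields have characteristic zero. A polarization $\lambda$ of a $g$-dimensional abelian variety
$A/K$ is viewed as a Galois-invariant ample class in the N\'eron--Severi group of $A_{\overline K}$,
and $\chi(\lambda)=\lambda^g/g!$. Recall that an ample line bundle on an abelian variety has a
non-zero section. For a symmetric matrix $Y$ we write $Y[\xi]={}^t\xi Y\xi$.
The unit disc is denoted by $\Delta$.

We call a finite subgroup $\Gamma\subset A(K)$ {\it $m$-dense} if no effective divisor of class
$m\lambda$ on $A_{\overline K}$ contains $\Gamma$. Such divisors are parametrized by a scheme of finite
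type. So the notion is insensitive to field extension, and spreads from the generic fibre of a family
to a Zariski-open set of fibres.

All three theorems rest on the following criterion.

\begin{proposition}\label{crit}
For $g,c\ge1$ there are integers $E=E(g,c)\ge1$ and $m=m(g,c)\ge14$ with the following property.
Let $V$ be a projective manifold of dimension $d\ge1$, $(A,\lambda)$ a polarized abelian variety over
$K=\C(V)$, and $\Gamma\subset A(K)$ a finite subgroup. Assume:
\begin{itemize}
\item[(1)] $\dim A=g$ and $\chi(\lambda)=c$;
\item[(2)] $A$ has maximal variation; and
\item[(3)] $E\Gamma$ is $m$-dense.
\end{itemize}
Then $V$ is of general type and pseudo-hyperbolic.
\end{proposition}

Lemma \ref{fix} serves both to handle finite monodromy and to descend to a field of moduli.

\begin{lemma}\label{fix}
Let $\sigma\ne1$ be an automorphism of a polarized abelian variety $(A,\lambda)$ over an algebraically
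closed field. Then $\ker(\sigma-1)$ lies in an effective divisor $D$ such that $12\lambda-D$ is nef.
\end{lemma}

\begin{proof}
A line bundle of class $3\lambda$ is very ample. So there is an effective divisor $H$ of this class
which contains $0$ but not the image of $\sigma-1$. Put $D=(\sigma-1)^*H$. Since
$(\sigma-1)^*\lambda+(\sigma+1)^*\lambda=2\sigma^*\lambda+2\lambda=4\lambda$,
the class $12\lambda-D=3(\sigma+1)^*\lambda$ is nef.
\end{proof}

\begin{setup}\label{theta}
{\bf Two functions on Siegel space.}
Let $(A',\lambda')$ be a principally polarized complex abelian variety of dimension $g$, and
$\Gamma'\subset A'$ a finite subgroup. Let $m>0$ be even and put $\nu=m^g$.
If $L$ is a symmetric line bundle of class $\lambda'$, then $L^m$ does not depend on $L$.
Give $L^m$ a metric with translation-invariant curvature, and let $s_1,\dots,s_\nu$ be a basis of
$H^0(L^m)$, orthonormal for the Haar probability measure. The number
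$$\Phi(A',\Gamma'):=\max_{x_1,\dots,x_\nu\in\Gamma'}\big\|\det(s_i(x_j))\big\|^{4/\nu}$$
is independent of these choices. It is positive exactly when no non-zero section of $L^m$
vanishes on $\Gamma'$.

Write $A'=\C^g/(\tau\Z^g+\Z^g)$ with $\tau$ in the Siegel space $\HH_g$, and $Y=\operatorname{Im}\tau$.
The theta functions of level $m$,
$$\theta_\alpha(z;\tau)=\sum_{\xi\in\alpha+\Z^g}\exp\big(\pi im\,\tau[\xi]+2\pi im\,{}^t\xi z\big),
\qquad \alpha\in\tfrac1m\Z^g/\Z^g,$$
form a basis of $H^0(L^m)$. For the standard metric, the norm of $\theta_\alpha$ at $z=\tau p+q$
(with $p,q$ real) is the absolute value of
$$\Theta_\alpha(p,q;\tau):=e^{\pi im\,\tau[p]}\,\theta_\alpha(z;\tau)
=\sum_{\xi\in\alpha+\Z^g}\exp\big(\pi im\,\tau[\xi+p]+2\pi im\,{}^t\xi q\big).$$
Integrating in $q$ and then in $p$ shows that the $\theta_\alpha$ are orthogonal, of squared
norm $\det(2mY)^{-1/2}$. Hence, with $x_j=\tau p_j+q_j$,
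\begin{equation}\label{phi}
\Phi(A',\Gamma')=\det(2mY)\max_{x_1,\dots,x_\nu\in\Gamma'}
\big|\det\big(\Theta_\alpha(p_j,q_j;\tau)\big)_{\alpha,j}\big|^{4/\nu}.
\end{equation}

The Hodge bundle is ample on the Satake compactification. So we can fix finitely many cusp forms
$F_i$ for $\mathrm{Sp}_{2g}(\Z)$, of one weight $w=w(g)$, with no common zero on $\HH_g$. Put
$$\Psi(A'):=\det Y\cdot\max_i|F_i(\tau)|^{2/w}>0.$$
The Fourier series of $F_i$ converges absolutely, and involves only terms $\exp(2\pi i\tr(R\tau))$
with $R$ positive definite and $2R$ integral.

Suppose that $Y=Y_1+Y_2$, where $Y_2\ge\varepsilon I$ with $\varepsilon>0$, and $Y_1=\diag(Z,0)$ with
$Z$ positive definite of size $r\ge1$. The inequality of arithmetic and geometric means gives
$\tr(RY_1)\ge\frac12(\det Z)^{1/r}$. Estimating both series termwise, we get
\begin{align}
|F_i(\tau)|&\le C\exp\big(-\pi(\det Z)^{1/r}\big),\label{estF}\\
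|\Theta_\alpha(p,q;\tau)|&\le C\exp\big(-\pi m\min_{\xi\in\alpha+\Z^g}Y_1[\xi+p]\big),\label{estT}
\end{align}
with $C=C(g,m,\varepsilon)$. For $\tau$ in Siegel's fundamental domain we may take $Y_1=Y_2=Y/2$
and a fixed $\varepsilon$. This gives
$\Phi\Psi\le C'(\det Y)^2\exp(-\frac\pi w(\det Y)^{1/g})$.
So {\it $\Phi\Psi$ is bounded in terms of $g$ and $m$.}
\end{setup}

\begin{setup}\label{start}
{\bf Proof of Proposition \ref{crit}.}
The invariant K\"ahler form $\omega=-\ddb\log\det Y$ on $\HH_g$ has non-positive bisectional curvature,
and its holomorphic sectional curvature is bounded above by a negative constant.
Both properties pass to submanifolds and bound their Ricci curvature. So there is $\kappa=\kappa(g)>0$
such that, on every immersed submanifold of dimension $h\ge1$,
\begin{equation}\label{ric}
\ddb\log(\omega^h/dv)\ge\kappa\,\omega ,
\end{equation}
where $dv$ is the Euclidean volume form of local coordinates. Put
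$$e=\#\mathrm{GL}_{2g}(\Z/3c),\qquad \mu=8e/\kappa,\qquad b=12c^2+2 .$$
Choose an integer $E_0$ and an even integer $m\ge14$ with
\begin{equation}\label{const}
E_0^{1/g}>2w\mu,\qquad m>16\mu,\qquad \lfloor m/(2b)\rfloor\ge2^g\mu ,
\end{equation}
and set $E=E_0!$.

Choose a dense Zariski-open $V^\circ\subset V$ over which $(A,\lambda,\Gamma)$ extends to a polarized
abelian scheme $\cA$ with torsion sections, the period map is an immersion, and $E\Gamma$ is $m$-dense
in every fibre. For $x\in V^\circ$, consider the isogenies $\varphi:\cA_x\to A'$ with
$\lambda=\varphi^*\lambda'$ for a principal polarization $\lambda'$.
They have degree $c$, and their kernels are the maximal isotropic subgroups of $\ker\lambda$,
of which there are finitely many. Define
$$U(x):=\max_\varphi\ \Phi\big(A',\varphi(E\Gamma_x)\big)\,\Psi(A').$$
By (3) and \ref{theta}, $U$ is positive, continuous and bounded on $V^\circ$.

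The pullback of $\omega$ by the local period map of $A'$ is the curvature of the Hodge bundle, so it
does not depend on $\varphi$. It is a K\"ahler form on $V^\circ$, again denoted by $\omega$.
The coordinates $p,q$ of a torsion section are locally constant. Thus the determinants in
\eqref{phi} are locally holomorphic on $V^\circ$, and
\begin{equation}\label{psh}
\ddb\log U\ge-2\omega .
\end{equation}
\end{setup}

\begin{claim}\label{key}
Let $\rho:\Delta^*\times\Delta^h\to V^\circ$ be holomorphic $(h\ge0)$, $t$ the coordinate on $\Delta^*$,
and $T$ the monodromy on the first homology of the fibres of $\rho^*\cA$.
\begin{itemize}
\item[(1)] If $T=1$, then $\rho^*\omega$ extends smoothly across $t=0$.
\item[(2)] If $T\ne1$, then $U\circ\rho=O(|t|^{8/\kappa})$ near the origin.
\end{itemize}
\end{claim}

\begin{proof}
Since $\HH_g$ is isomorphic to a bounded convex domain, a single-valued period map extends across
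$t=0$ with values in $\HH_g$. This proves (1).

For (2), substitute $t=s^e$; we must show that $U=O(|s|^\mu)$. By the monodromy theorem
\cite{Sc}, $T$ is quasi-unipotent. As $T^e\equiv1 \pmod{3c}$, the operator $T^e$ is unipotent and
each $\ker\varphi$ is single-valued in $s$. So we may fix $\varphi$, and let $\tau$ be the period matrix
of $A'$.

\smallskip
{\it Case 1: $T^e\ne1$.}
By the nilpotent orbit theorem in weight one \cite{Sc}, we have $(T^e-1)^2=0$ and, in a suitable
symplectic basis,
$$\tau=\frac{\log s}{2\pi i}\,N+\tau_0,\qquad N=\diag(N_1,0).$$
Here $N_1$ is a positive definite integral matrix of size $r\ge1$, and $\tau_0$ is holomorphic at the
origin, with lower right block in $\HH_{g-r}$. So near the origin \eqref{estF} and \eqref{estT} apply,
for a fixed $\varepsilon$, with
$$Y_1=\frac{\log(1/|s|)}{4\pi}\,N .$$
In particular the $F_i$ and $\Theta_\alpha$ are bounded. Also $\det Y=O(\log^g(1/|s|))$.

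If $\det N_1>E_0$, then \eqref{estF} gives $|F_i|^{2/w}=O(|s|^{E_0^{1/g}/(2w)})$, and we are done
by \eqref{const}.

Suppose that $\det N_1\le E_0$, so that $\det N_1$ divides $E$. A section $\tau p+q$ in
$\varphi(\Gamma)$ is single-valued, while $\tau$ changes to $\tau+N$ around $s=0$.
Hence $Np\in\Z^g$, and the first $r$ coordinates of $Ep$ are integers. So every section in
$\varphi(E\Gamma)$ has a representative $\tau p+q$ with $Np=0$. Then \eqref{estT} reads
$$\Theta_\alpha(p,q;\tau)=O\big(|s|^{m\|\alpha\|^2/4}\big),
\qquad\text{where }\ \|\alpha\|^2:=\min_{\xi\in\alpha+\Z^g}N[\xi].$$
Let $\beta=(\frac12,0,\dots,0)$, which lies in $\frac1m\Z^g$.
For $\xi\in\beta+\Z^g$, the number $N[2\xi]$ is a positive integer, so $\|\beta\|\ge1/2$.
By the triangle inequality, $\|\alpha\|^2+\|\alpha+\beta\|^2\ge1/8$ for all $\alpha$.
Thus $\sum_\alpha\|\alpha\|^2\ge\nu/16$, and each determinant in \eqref{phi} satisfies
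$|\det|^{4/\nu}=O(|s|^{m/16})$. Again we are done by \eqref{const}.

\smallskip
{\it Case 2: $T^e=1$.}
As in (1), the families, the isogeny $\varphi$ and the torsion sections extend across $s=0$.
So $\Psi$ and $\det Y$ are bounded near the origin, and the determinants in \eqref{phi} are holomorphic there.

Fix $z\in\Delta^h$, and consider the fibres $\cA_0$ and $A'_0$ over $(0,z)$.
Multiplying $s$ by $\exp(2\pi i/e)$ transforms the Hodge filtration by $T^{\pm1}$, so $T$ preserves
it at $s=0$. Hence $T$ is induced by an automorphism $\sigma\ne1$ of $(\cA_0,\lambda)$.
The sections in $\Gamma$ are single-valued in $t$, so $\sigma$ fixes them.
Take $D$ as in Lemma \ref{fix}, and let $\psi:A'_0\to\cA_0$ be the isogeny with $\psi\varphi=[c]$.
Then $\psi^*D$ contains $\varphi(\Gamma)$. Since $\psi^*\lambda=c^2\lambda'$, the class
$b\lambda'-\psi^*D$ is ample. Therefore some non-zero $u\in H^0(A'_0,L^b)$ vanishes on $\varphi(\Gamma)$;
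here $L$ is the bundle of Riemann's theta function.

Put $J=\lfloor m/(2b)\rfloor$. The subspaces $u^jH^0(A'_0,L^{m-jb})$, for $0\le j\le J$, form a
decreasing filtration of $H^0(A'_0,L^m)$, and have dimension $(m-jb)^g\ge\nu/2^g$.
A basis adapted to it has the form $u^{j_i}u_i$ $(1\le i\le\nu)$, with
$$\sum_i j_i=\sum_{j=1}^J(m-jb)^g\ge J\nu/2^g\ge\mu\nu .$$
Extend $u$ and the $u_i$ over $\Delta\times\{z\}$ by keeping constant their coefficients in the
theta bases of their levels. The products $u^{j_i}u_i$ are then combinations of the $\theta_\alpha$,
by a holomorphic matrix which is invertible at $s=0$. Along a section in $\varphi(\Gamma)$,
the product $u^{j_i}u_i$ vanishes to order at least $j_i$ at $s=0$.
So each determinant in \eqref{phi} vanishes to order at least $\mu\nu$ on $\Delta\times\{z\}$.
As $z$ is arbitrary, it is $O(|s|^{\mu\nu})$ near the origin. The claim follows.
\end{proof}

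We return to Proposition \ref{crit}. On coordinate charts of $V$, the functions
$$f=\log(\omega^d/dv)+\tfrac\kappa4\log U$$
are the local weights of a metric on $K_V$ over $V^\circ$.
By \eqref{ric} and \eqref{psh}, $\ddb f\ge\frac\kappa2\omega$.
Near a general point of a divisor in $V\setminus V^\circ$, the set $V^\circ$ has the form
$\Delta^*\times\Delta^{d-1}$. There the Schwarz lemma bounds $\omega$ by a multiple of the Poincar\'e
metric, so $\omega^d/dv=O(|t|^{-2})$. By Claim \ref{key}, $f$ is bounded above near this point.
Hence $f$ extends plurisubharmonically outside a subset of codimension two, and then everywhere.

Thus $c_1(K_V)$ contains a closed positive current $\Omega$ with $\Omega\ge\frac\kappa2\omega$ on
$V^\circ$. By \cite[Theorem 1.2]{Bo}, the volume of $K_V$ is at least $\int_V\Omega_{\rm ac}^d$,
where $\Omega_{\rm ac}$ is the absolutely continuous part (we suppress factors of $2\pi$).
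This integral is positive, so $V$ is of general type.

Next let $\rho:\Delta\to V$ be a non-constant holomorphic map whose image meets $V^\circ$.
Outside a discrete set we can write $\rho^*(U^{\kappa/4}\omega)=\gamma\,i\,dt\wedge d\bar t$.
As above, Claim \ref{key} shows that $\gamma$ is locally bounded on $\Delta$.
So $\log\gamma$ extends subharmonically, and by \eqref{ric} and \eqref{psh},
$$\ddb\log\gamma\ \ge\ \tfrac\kappa2(\sup U)^{-\kappa/4}\,\gamma\,i\,dt\wedge d\bar t$$
in the sense of currents. The Ahlfors--Schwarz lemma \cite[Lemma 3.2]{De} bounds $\gamma(0)$
independently of $\rho$. So on $V^\circ$ the Kobayashi--Royden metric of $V$ dominates a positive
multiple of the continuous Hermitian metric $U^{\kappa/4}\omega$.
Hence $V$ is hyperbolic modulo $V\setminus V^\circ$, and Proposition \ref{crit} is proved.

\medskip
The next lemma arranges condition (3) of Proposition \ref{crit}.
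For the zero abelian variety we set $E=1$ and $m=14$; its trivial subgroup is $m$-dense.

\begin{lemma}\label{red}
For every $g\ge1$ there are integers $n_1(g),c_1(g)\ge1$ with the following property.
Let $(A,\lambda)$ be a principally polarized abelian variety of dimension $g$ over a field $K$, and
$P\in A(K)$ a torsion point. Then there are an abelian $K$-subvariety $B$ and a divisor $n$ of $n_1(g)$
such that:
\begin{itemize}
\item[(1)] $Q:=nP$ lies in $B$, and $c:=\chi(\lambda_{|B})\le c_1(g)$;
\item[(2)] $\langle EQ\rangle$ is $m$-dense in $B$, for $E=E(\dim B,c)$ and $m=m(\dim B,c)$; and
\item[(3)] $(B,\lambda_{|B},Q)$ has no non-trivial automorphism over $\overline K$.
\end{itemize}
\end{lemma}

\begin{proof}
Start with $B=A$ and $n=1$, and suppose that (2) fails.
Let $Z\subsetneq B_{\overline K}$ be the set-theoretic intersection of all effective divisors of class
$m\lambda_{|B}$ containing $\langle EQ\rangle$. It is non-empty, Galois-stable, and invariant under
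translation by $EQ$. So its stabilizer
$$G=\bigcap_{z\in Z}(Z-z)$$
is a proper algebraic $K$-subgroup of $B$ containing $EQ$. It too is an intersection of divisors of
class $m\lambda_{|B}$.

Embed $B_{\overline K}$ by a line bundle $H$ of class $3m\lambda_{|B}$. If $D$ has class $m\lambda_{|B}$,
then $H(-D)$ is globally generated. Hence $G$ is set-theoretically a linear section of $B$.
By B\'ezout's inequality \cite[Example 12.3.1]{Fu},
$$[G:G^0]\cdot\deg_HG^0\le\deg_HB .$$
This bounds $[G:G^0]$ and $\chi(\lambda_{|G^0})$ in terms of $\dim B$ and $c$.
Replace $(B,n)$ by $(G^0,[G:G^0]En)$ and repeat. The dimension drops, so (2) holds after at most $g$
steps. At each step $(c,n)$ lies in a finite set depending only on $g$, which gives $n_1$ and $c_1$.

If $\sigma\ne1$ were an automorphism of the triple, Lemma \ref{fix} would give an effective divisor
$D\supset\langle Q\rangle$ with $m\lambda_{|B}-D$ ample. Adding an effective divisor of this class
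to $D$ would contradict (2). This proves (3).
\end{proof}

By (3), the moduli stack of polarized abelian varieties with a point of given order agrees with its
coarse space near the triple. So the triple has a model over its {\it field of moduli}, the residue
field of its point on the coarse space. Forgetting the torsion point is a finite map of coarse spaces.
Hence this model has maximal variation over the field of moduli.

\begin{setup}
{\bf Proofs of Theorems \ref{ThA} and \ref{ThB}.}
By Zarhin's trick \cite{Za}, $(A\times A^\vee)^4$ has a principal polarization $\lambda$ over $K$.
Place $P$ in the first factor, apply Lemma \ref{red}, and set $n_0(g)=n_1(8g)$.
The projection $B_1$ of $B$ to the first factor $A$ contains $n_0P$, and $\Var(B)\ge\Var(B_1)$.

In Theorem \ref{ThA}, $B_1$ has maximal variation, and hence so does $B$.
Proposition \ref{crit}, applied to $B$ and $\langle Q\rangle$, gives the result.

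In Theorem \ref{ThB}, we may assume that $B_1$ is not isotrivial. Then the field of moduli of
$(B,\lambda_{|B},Q)$ is $\C(W)\subset K$ for a projective manifold $W$ of dimension $\Var(B)>0$.
Proposition \ref{crit} applies to the model over $\C(W)$, and yields (2).
\end{setup}

\begin{setup}
{\bf Proof of Theorem \ref{ThC}.}
By Weil restriction and Zarhin's trick, it is enough to bound the exponent of $A(\Q)[\ell^\infty]$ for
principally polarized abelian varieties $A/\Q$ of a fixed dimension $g$.
All of these occur as fibres over rational points in one family of finite type over $\Q$, namely the
universal family with a linear rigidification \cite[Proposition 7.3]{MFK}.
So it suffices to prove the claim below.
\end{setup}

\begin{claim}
Assume the Bombieri--Lang conjecture over $\Q$. Let $\cA\to S$ be a principally polarized abelian scheme
of relative dimension $g$, with $S$ of finite type over $\Q$.
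Then the exponent of $\cA_s(\Q)[\ell^\infty]$ is bounded for $s\in S(\Q)$.
\end{claim}

\begin{proof}
By Noetherian induction we may assume that $S$ is smooth and integral, and that the claim holds over
every proper closed subset. The scheme $S_r$ of points of exact order $\ell^r$ is finite \'etale over $S$.
If, for some $r$, no component of $S_r$ has dense rational points, then the image of $S_r(\Q)$ lies in
a proper closed subset of $S$, and we are done.

Suppose instead that each $S_r$ has a component $V_r$ with dense rational points.
It is geometrically integral. Embed $K_r=\Q(V_r)$ in a fixed algebraic closure $\overline K$ of $\Q(S)$.
Lemma \ref{red}, applied to the tautological point, gives a triple $(B_r,\lambda_r,Q_r)$ over $K_r$
in which $Q_r$ has order at least $\ell^r/n_1(g)$.
Its field of moduli over $\Q$ is a subfield $\Q(W_r)\subset K_r$, with $W_r$ smooth and projective.
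Being dominated by $V_r$, the variety $W_r$ is geometrically integral and has dense rational points.
If $\dim W_r>0$, then Proposition \ref{crit}, applied after base change to $\C$, shows that $W_r$ is of
general type, against the conjecture.

So the field of moduli is $\Q$, and the triple is isomorphic over $\overline K$ to a triple
$(B'_r,\lambda'_r,Q'_r)$ defined over $\Q$.
Abelian subvarieties of $\cA_{\overline K}$ with $\chi\le c_1(g)$ form a bounded family and are rigid,
so they are finite in number. Hence infinitely many $(B'_r,\lambda'_r)$ are twists of a single polarized
abelian variety $(B',\lambda')$ over $\Q$. Each twist becomes trivial over a number field of degree at most
$\#\operatorname{Aut}(B'_{\overline\Q},\lambda')$.
Thus $B'$ has torsion points of unbounded order and bounded degree.
They have canonical height zero, which contradicts Northcott's theorem.
\end{proof}

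\begin{setup}
{\bf Proof of Corollary \ref{CorA}.}
Let $V$ be a resolution of a positive-dimensional subvariety through $x$, and $(A,\lambda,P)$ the triple
at its geometric generic point. Since abelian subvarieties specialize, $A$ is simple.
If $\sigma\ne1$ is an automorphism of $(A,\lambda)$, then $\sigma-1$ is an isogeny.
Its degree is at most $4^g$, because the eigenvalues of $\sigma$ on homology are roots of unity.
So $\sigma$ cannot fix $P$. Hence the triple has a model over $\C(V)$.
This model has maximal variation and $n_0P\ne0$, so Theorem \ref{ThA} applies to $V$.
Finally, an entire curve through $x$ would lift to a Zariski-dense entire curve in a resolution of its
Zariski closure, which pseudo-hyperbolicity forbids.
\end{setup}

\begin{setup}
{\bf Proof of Corollary \ref{CorB}.}
A large integer has a large prime power factor. So we may assume that the cyclic subgroup has large
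order $\ell^a$. Let $\Gamma$ be its subgroup of order $q=\ell^{\lceil a/2\rceil}$, and
$\eta:\operatorname{Gal}(\overline K/K)\to(\Z/q)^\times$ the character of $\Gamma$.
Put $e=\#\mathrm{GL}_{2g}(\Z/3)$. The monodromy $T$ around any prime divisor of $V$ satisfies
$(T^e-1)^2=0$. Applying this to the subgroup of order $\ell^a$, we see that $\eta(T)$ lies in
$$H=\{u\in(\Z/q)^\times\mid u^e=1\},\qquad \#H\le2e .$$
Let $K_1\subset K_2$ be the fixed fields of $\eta^{-1}(H)$ and $\ker\eta$.
By purity of the branch locus, the normalization $V_1$ of $V$ in $K_1$ is finite \'etale over $V$.

The Weil restriction $A_1$ of $A_{K_2}$ to $K_1$ has dimension at most $2eg$ and a $K_1$-point of order $q$.
Geometrically it is a power of $A$, so all its non-zero abelian subvarieties have maximal variation.
Thus Theorem \ref{ThA} applies to $V_1$ as soon as $q>n_0(g')$ for all $g'\le2eg$.
Both conclusions descend along the finite \'etale cover $V_1\to V$.
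\end{setup}

\begin{thebibliography}{MFK}

\bibitem[AV]{AV} D. Abramovich and A. V\'arilly-Alvarado,
Level structures on abelian varieties, Kodaira dimensions, and Lang's conjecture,
Adv. Math. 329 (2018).

\bibitem[BT]{BT} B. Bakker and J. Tsimerman,
The geometric torsion conjecture for abelian varieties with real multiplication,
J. Differential Geom. 109 (2018).

\bibitem[BL]{BL} C. Birkenhake and H. Lange,
Complex Abelian Varieties, 2nd ed., Springer, 2004.

\bibitem[Bo]{Bo} S. Boucksom,
On the volume of a line bundle, Internat. J. Math. 13 (2002).

\bibitem[Br]{Br} Y. Brunebarbe,
A strong hyperbolicity property of locally symmetric varieties,
Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).

\bibitem[Ca]{Ca} A. Cadoret,
The $\ell$-primary torsion conjecture for abelian surfaces with real multiplication,
RIMS K\^oky\^uroku Bessatsu (2012).

\bibitem[CT]{CT} A. Cadoret and A. Tamagawa,
Uniform boundedness of $p$-primary torsion of abelian schemes, Invent. Math. 188 (2012).

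\bibitem[De]{De} J.-P. Demailly,
Algebraic criteria for Kobayashi hyperbolic projective varieties and jet differentials,
Proc. Sympos. Pure Math. 62, Part 2, Amer. Math. Soc., 1997.

\bibitem[Fu]{Fu} W. Fulton, Intersection Theory, 2nd ed., Springer, 1998.

\bibitem[GG]{GG} Z. Gao and K. Gu,
Uniformity in rational torsion and small points on abelian varieties, arXiv:2608.22285.

\bibitem[HS]{HS} M. Hindry and J. H. Silverman,
The canonical height and integral points on elliptic curves, Invent. Math. 93 (1988).

\bibitem[HT]{HT} J.-M. Hwang and W.-K. To,
Uniform boundedness of level structures on abelian varieties over complex function fields,
Math. Ann. 335 (2006).

\bibitem[JSX]{JSX} Z. Ji, J. Song and J. Xie,
A geometric approach to the uniform boundedness of $\ell$-primary torsion points, arXiv:2601.15089.

\bibitem[Ko]{Ko} S. Kobayashi, Hyperbolic Complex Spaces, Springer, 1998.

\bibitem[Lo]{Lo} N. Looper,
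Arakelov--Green's functions for dynamical systems on projective varieties, preprint, 2024.

\bibitem[LY]{LY} N. Looper and J. W. Yap,
Uniform boundedness of small points on abelian varieties over function fields, arXiv:2603.23396.

\bibitem[Ma]{Ma} Yu. I. Manin,
The $p$-torsion of elliptic curves is uniformly bounded, Izv. Akad. Nauk SSSR Ser. Mat. 33 (1969).

\bibitem[Me]{Me} L. Merel,
Bornes pour la torsion des courbes elliptiques sur les corps de nombres, Invent. Math. 124 (1996).

\bibitem[MFK]{MFK} D. Mumford, J. Fogarty and F. Kirwan,
Geometric Invariant Theory, 3rd ed., Springer, 1994.

\bibitem[Na]{Na} A. M. Nadel,
The nonexistence of certain level structures on abelian varieties over complex function fields,
Ann. of Math. 129 (1989).

\bibitem[Ph]{Ph} P. Philippon,
Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs, Bull. Soc. Math. France 114 (1986).

\bibitem[Sc]{Sc} W. Schmid,
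Variation of Hodge structure: the singularities of the period mapping, Invent. Math. 22 (1973).

\bibitem[Za]{Za} Yu. G. Zarhin,
A finiteness theorem for unpolarized abelian varieties over number fields with prescribed places
of bad reduction, Invent. Math. 79 (1985).

\end{thebibliography}

\end{document}
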